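\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\HH{{\mathbf H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Minimal surfaces asymptotic to two planes]{A uniqueness theorem for minimal surfaces asymptotic to two transverse planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine all minimal surfaces of $\R^3$ that look, from far away, like two intersecting planes. The classical examples are Scherk's singly periodic surfaces
$$S_\theta=\Big\{(x_1,x_2,z):\ \cos z=\cos^2\theta\,\cosh\frac{x_1}{\cos\theta}-\sin^2\theta\,\cosh\frac{x_2}{\sin\theta}\Big\},\qquad 0<\theta<\frac\pi2 .$$
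Our main result says that there are no others.

\begin{theorem}\label{main}
Let $M$ be a connected, properly immersed minimal surface of $\R^3$. Suppose that $\lambda_k^{-1}M$ converges as a varifold, for some sequence $\lambda_k\to\infty$, to the sum of two distinct planes of multiplicity one. Then, up to a rigid motion and a dilation, $M=S_\theta$ for some $\theta$.
\end{theorem}

No periodicity, symmetry, curvature bound or rate of convergence is assumed, and the tangent cone at infinity is not assumed to be unique.

Meeks and Wolf \cite{MW} conjectured that a connected, nonflat, properly immersed minimal surface with the area growth of two planes is a catenoid or a Scherk surface. This is the Scherk uniqueness conjecture of \cite{MP}. They proved it for surfaces with an infinite symmetry group, and so showed that Scherk's surfaces are the only \emph{periodic} desingularizations of two intersecting planes. Periodic surfaces whose quotient has genus zero are treated in \cite{MR} and \cite{PT}. To our knowledge, Theorem~\ref{main} was not known without a symmetry hypothesis. It settles the part of the conjecture that concerns Scherk's surfaces:

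\begin{theorem}\label{growth}
Let $M$ be a connected, properly immersed minimal surface of $\R^3$ whose area in $B_R(0)$ is at most $2\pi R^2$ for all $R$. Then $M$ is a plane, or $M$ is a Scherk surface, or every tangent cone of $M$ at infinity is a plane of multiplicity $2$.
\end{theorem}

In the last case the conjecture predicts a catenoid. We do not prove this.

The periodicity in Theorem~\ref{main} comes from the following fact of potential theory.

\begin{theorem}\label{convex}
For $t_1<\dots<t_{2n}$ let $E=\R\setminus\bigcup_{j=1}^n(t_{2j-1},t_{2j})$. Let $u$ be the continuous function on $\C$ that vanishes on $E$, is harmonic off $E$, and for which $u(\zeta)-|\im\zeta|$ is bounded. Then $\int_\R u\,dx$ is a convex function of $(t_1,\dots,t_{2n})$.
\end{theorem}

Theorem~\ref{convex} is proved in Section~\ref{s:convex}, and Theorems~\ref{main} and \ref{growth} in Section~\ref{s:main}.

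Our starting point is the method that Wickramasekera \cite{W} applied to stable hypersurfaces of multiplicity at most 2, which builds on work of Simon \cite{S} and Hardt and Simon \cite{HS}. A two-sheeted surface is blown up off a pair of planes, the four half-sheets of the blow-up are shown to join into two harmonic functions, and an alternative for the excess at several scales is iterated. In \cite{W} the sheets really cross, and the estimates are centered at points of density at least 2. Our surfaces are unstable and have no such points. The crossing is replaced by a row of necks of unknown sizes.

We show in Section~\ref{s:blowup} that the two harmonic functions survive, and that the necks add just one term to the blow-up: a constant multiple of length measure on the axis. In Section~\ref{s:wings} we deduce that all necks have comparable size and that the four wings of $M$ are asymptotically symmetric. Alexandrov reflection then gives two planes of symmetry (Section~\ref{s:sym}). Here we follow Schoen \cite{Sc} and Meeks and Wolf \cite{MW}, and use limits of translates as in \cite{BCN}.

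After this, $M$ is described by the infinite sequence of heights at which it meets its axis. In the periodic case, Meeks and Wolf solve the resulting finite dimensional problem by a continuity argument based on Teichm\"uller theory. We observe instead that the sequence is a critical point of a sum of two functionals of the type in Theorem~\ref{convex}, and we use convexity to compare the sequence with its own shift. The proof of Theorem~\ref{convex} is a relative of Courant's nodal domain argument.

For \emph{area minimizing} surfaces of density two in higher codimension, a classification was recently obtained by Edelen, Franco Reyna and Minter \cite{EFM}. For the local theory of stationary varifolds of multiplicity 2, under hypotheses that exclude necks, see \cite{KMW} and the references there.

\section{Notation and preliminaries}

Points of $\R^3$ are written $X=(x_1,x_2,z)$. We put $X'=(x_1,x_2,0)$ and $r=|X'|$, and call $e_3$ vertical and $z$ the height.

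$M$ always denotes a connected, nonflat, properly immersed minimal surface with
$$\Theta(p,s):=(\pi s^2)^{-1}\,{\rm area}(M\cap B_s(p))\le2\qquad\text{for all }p,\ s .$$
By the monotonicity formula, this bound holds under the hypotheses of Theorems~\ref{main} and~\ref{growth}. A point of density 2 would make $M$ a cone. So $M$ is embedded, and it divides $\R^3$ into two components. Its unit normal is $\nu$ and its second fundamental form is $A$.

A \emph{limit of $M$} is a varifold limit of images of $M$ under rigid motions and dilations. It is stationary and integral \cite{A}, with density ratios at most 2.

\begin{lemma}\label{planes}
Let $V$ be a limit of $M$.
\begin{itemize}
\item[(a)] If $\nu\cdot e=0$ $V$-almost everywhere in a ball, where $|e|=1$, then in that ball $V$ is a sum of planes parallel to $e$.
\item[(b)] If $V$ is a cone, it is a sum of at most two planes.
\end{itemize}
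\end{lemma}

\begin{proof}
In (a), $V$ is invariant in the direction $e$ within the ball. The cross section in (a) and the link in (b) are stationary integral $1$-varifolds, hence locally finite geodesic nets \cite{AA}. At most four arcs, counted with multiplicity, meet at a vertex. If there were three, Allard's theorem \cite{A} would give a small circle crossing the approximating surfaces transversally exactly three times. This is impossible, since these surfaces separate $\R^3$. Two or four unit vectors of a plane with sum zero form opposite pairs, so every arc continues straight through every vertex.
\end{proof}

A \emph{pair} $P$ is a sum of two planes through $0$. If they are distinct, their intersection is the \emph{axis}. Fix a metric for varifold convergence in $B_4(0)$. We say that $(p,s)$ is \emph{$\delta$-close to $P$} if $s^{-1}(M-p)$ is within distance $\delta$ of $P$.

For $\vartheta>0$, Allard's theorem gives $\delta_0(\vartheta)>0$ with the following property. Suppose that the planes of $P$ make an angle at least $\vartheta$ and that $(p,s)$ is $\delta_0$-close to $P$. Then $M\cap B_{3s}(p)$, outside the $s/100$ neighborhood of the axis of $p+P$, consists of four graphs over the half-planes of $p+P$, with scaled $C^1$ norms at most $\vartheta/100$. The parts of these graphs in $B_{5s/2}(p)$ at distance at least $s/10$ from the axis are the \emph{wings at $(p,s)$}.

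We take $\delta_0$ so small that, in addition, a limit of $M$ which is $\delta_0$-close to $P$ and is a sum of planes in $B_4(0)$ has exactly two planes meeting $B_3(0)$, and their common line is within $1/200$ of the axis of $P$ in $B_3(0)$.

On the wings at $(p,s)$ we have, for every unit vector $e$,
\begin{equation}\label{curv}
|A|^2\le C(\vartheta)\,s^{-4}\int_{M\cap B_{3s}(p)}(\nu\cdot e)^2 .
\end{equation}
If $\pm e$ is near the axis, this is the interior gradient estimate for the Jacobi field $\nu\cdot e$, because $|\nabla(\nu\cdot e)|=|A||e^\top|/\sqrt2$. Otherwise the integral is at least $cs^2$ and \eqref{curv} is clear. Our \emph{excess} is
$$\alpha(p,s)^2=\min_{|e|=1}s^{-2}\int_{M\cap B_s(p)}(\nu\cdot e)^2 .$$
It is positive if $B_s(p)$ meets $M$, since $M$ is not flat.

Finally, let $F(z)$ and $\chi(r)$ be smooth with compact support, with $\chi=1$ near $0$. Put $f=F'\chi$, $g=-F\,(r\chi)'$, $\nu_3=\nu\cdot e_3$ and $\nu_r=\nu\cdot X'/r$. Since $(rf)_r+g_z=0$, the first variation formula for the field $fX'+ge_3$ reads
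\begin{equation}\label{tension}
\int_M (f-g_z)\nu_3^2-rf_r\nu_r^2-(rf_z+g_r)\nu_r\nu_3=0 .
\end{equation}
Where $\chi=1$, the integrand is $2F'\nu_3^2-F''\,(X'\cdot\nu)\,\nu_3$.

\section{Blow-ups off transverse pairs of planes}\label{s:blowup}

The first lemma replaces the estimates at points of density at least 2 in \cite{S} and \cite{W}.

\begin{lemma}\label{descent}
For $\vartheta>0$ there are $\kappa,C>0$ such that the following holds, with $\delta_1=\delta_0(\vartheta/2)$. Let $(p_0,r_0)$ be $\delta_1$-close to a pair with vertical axis and angle at least $\vartheta$. Let $z_0$ be the height of $p_0$, let $r_j=2^{-j}r_0$, and suppose that
\begin{equation}\label{stop}
\sum_{j=0}^J\frac{\sqrt{\mu_j}}{r_j}\le\kappa,\qquad\text{where}\quad \mu_j=\int_{M\cap B_{4r_0}(p_0)\cap\{|z-z_0|<4r_j\}}\nu_3^2 .
\end{equation}
Then there are points $p_1,\dots,p_J=p$ of height $z_0$, with $|p_j-p|\le r_j/50$, such that each $(p_j,r_j)$ is $\delta_1$-close to a pair with vertical axis and angle at least $\vartheta/2$. If $X\in M$ has height $z_0$ and $|X-p|\le s\le r_0$, then
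\begin{equation}\label{support}
|(X-p)\cdot\nu(X)|\le Cr_J+C\sum_{j\le J,\ r_j\le 2s}\sqrt{\mu_j}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $p_j$ and its pair $P_j$ have been found, with $j<J$. We have $\mu_j\le\kappa^2r_j^2$. So for small $\kappa$, compactness and Lemma~\ref{planes}(a) show that in $B_{3r_j}(p_j)$ the surface is as close as we wish to two vertical planes. Their common line meets height $z_0$ at a point $p_{j+1}$ with $|p_{j+1}-p_j|\le r_j/100$, and they define $P_{j+1}$. By \eqref{curv} and \eqref{stop}, the normals of the wings change by at most $C\kappa$ in total between the scales $r_0$ and $r_j$. Hence the angle of $P_{j+1}$ is at least $\vartheta/2$, and the induction continues.

At height $z_0$, the part of $M$ with $r_j/2\le|X-p|\le r_j$ consists of four arcs of length at most $Cr_j$ that cross this annulus and lie on the wings at $(p_j,r_j)$. On these arcs
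$$|\nabla((X-p)\cdot\nu)|\le|A||X-p|\le C\sqrt{\mu_j}/r_j .$$
Integrating outward from $|X-p|=r_J$ gives \eqref{support}.
\end{proof}

\begin{proposition}\label{three}
For $\vartheta>0$ and $\Lambda\ge64$ there is $\delta>0$ such that the following holds. If $(p,s)$ is $\delta$-close to a pair of angle at least $\vartheta$ and $\alpha(p,s)^2\le\Lambda\,\alpha(p,s/\Lambda)^2$, then
$$\frac\Lambda2\le\frac{\alpha(p,s/\Lambda^2)^2}{\alpha(p,s/\Lambda)^2}\le2\Lambda .$$
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$. Normalize them so that $p=0$, $s=1$, and $e_3$ attains the minimum in $\beta:=\alpha(0,1)$. We omit the index of the sequence and pass to subsequences freely. Then $\beta\to0$, and the surfaces converge to a pair $P$ with vertical axis, smoothly away from the axis. Let $d_1,\dots,d_4$ be the horizontal unit vectors along the half-planes of $P$, in cyclic order, and let $n_i=e_3\times d_i$. Thus $n_3=-n_1$ and $n_4=-n_2$.

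\emph{Step 1: estimates near the axis.} For $|z|\le1/2$ apply Lemma~\ref{descent} with $p_0=(0,0,z)$ and $r_0=1/10$. Take for $J=J(z)$ the largest index satisfying \eqref{stop} and $r_J\ge\beta^2$, and call the resulting point $p(z)$. We have
\begin{equation}\label{mu}
\mu_j(z)\le\beta^2,\qquad \int\mu_j(z)\,dz\le8r_j\beta^2 .
\end{equation}
The first bound gives $r_{J(z)}\le K\beta$ for a constant $K$. By the second, for fixed $t>0$ the function $\sum_{r_j\ge t\beta}\sqrt{\mu_j}/r_j$ has $L^2(dz)$ norm at most $C\sqrt{\beta/t}$. Hence $r_{J(z)}/\beta\to0$ in measure. Consequently
\begin{equation}\label{L2}
\text{the right side of \eqref{support} has $L^2(dz)$ norm at most } C\beta\sqrt s+o(\beta).
\end{equation}
Since $\sqrt{\mu_j}\le\kappa r_j$ for $j\le J$, that right side is also at most $CN(z)$, where
$$N(z)=\beta+\sum_{r_j\ge K\beta}\sqrt{\mu_j(z)},\qquad \|N\|_{L^2}\le C\beta,\qquad \sup N\to0 .$$

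Choose $z_0$ with $N(z_0)\le C\beta$. By \eqref{support} on two adjacent wings, $p(z_0)'\to0$. Translate horizontally so that $p(z_0)'=0$. This moves our balls by $o(1)$, which will not affect their limiting integrals.

On compact subsets of $B_1(0)$ away from the axis, $|\nu_3|+|A|\le C\beta$. At one point of each wing, $|X'\cdot\nu|\le C\beta$. So on such sets the $i$th wing is the graph of a function of size $O(\beta)$ over a half-plane bounded by the $z$-axis, whose direction tends to $d_i$. After division by $\beta$, these functions converge locally smoothly to harmonic functions $v_i(r,z)$, $r>0$. Using \eqref{support} on two adjacent wings once more, we get $|p(z)'|\le CN(z)$. Hence $|X'\cdot\nu|\le CN(z)$ near the axis.

For small fixed $s$ let $T_s=M\cap\{r<s,\ |z|<1/2\}$, which has area at most $Cs$. If $r_j\ge K\beta$, the part of $T_s$ in a horizontal slab of thickness $8r_j$ has area at most $Csr_j$. For $r_j\ge s$ this follows from $\Theta\le2$. For $r_j<s$, cut the slab into slabs of thickness $r_j$. In each of them, Lemma~\ref{descent} covers $T_s$ by a ball of radius $3r_j$ and by strips of area at most $Cr_ir_j$ on the wings of scale $r_i$, where $r_j\le r_i\le4s$. Fubini's theorem now gives $\int_{T_s}\mu_j\le C\beta^2sr_j$. By Minkowski's inequality,
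\begin{equation}\label{tube}
\int_{T_s}(X'\cdot\nu)^2\le C\int_{T_s}N^2\le C\beta^2s .
\end{equation}

\emph{Step 2: the wings join.} Put $b_i=v_i-r\partial_rv_i$. At the point of the $i$th wing over $(r,z)$, with the normal near $n_i$,
$$(X-p(z))\cdot\nu=\beta b_i-p(z)\cdot n_i+o(1)N(z).$$
Add this for opposite wings and use \eqref{L2}. For $w=v_1+v_3$ we get $\|(w-r\partial_rw)(r,\cdot)\|_{L^2}\le C\sqrt r$. Integrating $\partial_r(w/r)$ gives $\|w(r,\cdot)\|_{L^2}\le C\sqrt r$. So $v_1+v_3$, and likewise $v_2+v_4$, extends harmonically across $r=0$ as an odd function of $r$.

Next let $a$ be a horizontal unit vector, and let $\phi\in C_c^\infty(-1/2,1/2)$ have integral zero. Apply the divergence theorem to $\phi(z)a$ on the part of $M$ enclosed by the four curves that lie over $\{r=s\}$. Since $\dv_M(\phi a)=-\phi'\nu_3\,(a\cdot\nu)$, the interior integral is at most $C\beta\sqrt s\sup|\phi'|$ in size. The boundary integral is
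$$\beta\sum_i(a\cdot n_i)\int\phi\,\partial_rv_i(s,z)\,dz+o(\beta),$$
the terms of order zero dropping out because $\int\phi=0$. Thus $\partial_r\partial_z(v_1-v_3)$ and $\partial_r\partial_z(v_2-v_4)$ tend to zero, as distributions in $z$, when $r\to0$. Also $\partial_zv_i\in L^2$ up to the axis. After mollifying in $z$ and reflecting, we see that $\partial_z(v_1-v_3)$ and $\partial_z(v_2-v_4)$ have even harmonic extensions.

It follows that the function $w_1$, equal to $\partial_zv_1$ and $-\partial_zv_3$ on the two halves of the first plane, is harmonic across the axis. So is the analogous function $w_2$ on the second plane. As $\partial_r^2v_i=-\partial_z^2v_i$, each $v_i$ is smooth up to $r=0$, and
\begin{equation}\label{cancel}
\sum_iv_i\,\partial_r\partial_zv_i=0\qquad\text{on }r=0 .
\end{equation}

\emph{Step 3: the contribution of the necks.} In $\{r<1/2,\ |z|<1/2\}$ the measures $\beta^{-2}\nu_3^2\,d{\mathcal H}^2$ on $M$ converge to $w_1^2\,d{\mathcal H}^2+w_2^2\,d{\mathcal H}^2+\omega$, where $\omega\ge0$ is carried by the axis. Divide \eqref{tension} by $\beta^2$ and pass to the limit. By \eqref{tube}, $T_s$ contributes $2\int F'\,d\omega$, up to an error that vanishes with $s$.

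On the $i$th wing put $\varphi=v_i/r$ and $Y=(rf,g)$. In the $(r,z)$-plane, $\dv(r^2\nabla\varphi)=0$ and $\dv Y=0$. Since $\beta^{-1}(\nu_r,\nu_3)\to\mp r\nabla\varphi$, the limiting integrand is the divergence of
$$\tfrac12r^2|\nabla\varphi|^2Y-r^2(Y\cdot\nabla\varphi)\nabla\varphi .$$
Its integral over $\{r>s\}$ therefore equals
$$\int_{r=s}\Big(\frac{\frac12F'b_i^2+Fb_i\,\partial_zv_i}{s}-\frac s2F'(\partial_zv_i)^2\Big)dz=\int_{r=0}F\,v_i\,\partial_r\partial_zv_i\,dz+O(s).$$
Here we used $b_i(s,z)=v_i(0,z)+O(s^2)$. Summing over $i$ and using \eqref{cancel} gives $\int F'\,d\omega=0$. So $\omega=\frac\tau2\,dz$ for a constant $\tau\ge0$.

\emph{Step 4: conclusion.} Fix $\rho\le1/2$. A direction attaining $\alpha(0,\rho)$ satisfies $\int_{B_\rho}(\nu\cdot e)^2\le\beta^2$. Looking at the wings, we see that it is proportional to $e_3+\beta b$ with $b$ horizontal and bounded. Replacing $\nu_3/\beta$ by $\nu_3/\beta+b\cdot\nu$ changes the integral of its square over $T_s$ by $O(\sqrt s)$. Minimizing over $b$ gives
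$$\frac{\alpha(0,\rho)^2}{\beta^2}\to\frac\tau\rho+h(\rho)\quad(\rho<\tfrac12),\qquad h(\rho)=\rho^{-2}\sum_{m=1,2}\int_{\{|x|<\rho\}}(w_m-w_m(0))^2 .$$
As the $w_m$ are harmonic, $h(\rho)/\rho^2$ is nondecreasing. Since $h(1/2)\le4$, we get $h(\rho)\le16\rho^2$. The hypothesis gives $\tau\Lambda+h(1/\Lambda)\ge1/\Lambda$, so $\tau>0$ and $\tau\Lambda\ge3h(1/\Lambda)$. The limit of the ratio in the statement thus lies in $[3\Lambda/4,\Lambda]$, a contradiction.
\end{proof}

\section{Asymptotic behavior of the wings}\label{s:wings}

In this section and the next, $M$ satisfies the hypotheses of Theorem~\ref{main}, with limit pair $P$. Choose coordinates in which the axis of $P$ is vertical and its half-planes have directions
$$d_1=(\cos\theta,\sin\theta,0),\quad d_2=(-\cos\theta,\sin\theta,0),\quad d_3=-d_1,\quad d_4=-d_2 .$$
Put $n_i=e_3\times d_i$. The graph of $v_i$ is the set of points $rd_i+v_i(r,z)n_i+ze_3$. Let $2\vartheta$ be the angle of $P$, and fix $\epsilon=1/200$ and $\Lambda=2^{1/\epsilon}$.

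\begin{lemma}\label{close}
For every $\delta>0$ there is $\epsilon_0>0$ such that $\Theta(p,\epsilon_0\ell)\ge2-\epsilon_0$ implies that $(p,s)$ is $\delta$-close to $P$ for all $s\ge\ell$. In particular, $P$ is the only tangent cone at infinity.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities that tend to zero with $\epsilon_0$. By monotonicity and Lemma~\ref{planes}(b), each $(p,s)$ with $s\ge\ell$ is $o(1)$-close to some pair $P_s$, and $P_s$ changes by $o(1)$ when $s$ changes by a bounded factor. For $s_0=\lambda_k$ with $k$ large, $P_{s_0}$ is $o(1)$-close to $P$.

Let $I\ni0$ be the maximal interval of integers $j$ such that $s_j=\Lambda^js_0\ge\ell$ and $P_{s_j}$ has angle at least $\vartheta$. The numbers $a_j=\alpha(p,s_j)^2$ are $o(1)$. By Proposition~\ref{three},
$$a_j\le\frac2\Lambda\max(a_{j-1},a_{j+1})$$
in the interior of $I$. Hence $\sum_{j\in I}\sqrt{a_j}\le C\sup\sqrt{a_j}=o(1)$. By \eqref{curv}, the normals of the wings change by $o(1)$ over this whole range of scales. So all these $P_s$ are $o(1)$-close to $P$, and $I$ contains every $j$ with $s_j\ge\ell$.
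\end{proof}

Fix $\delta\le\delta_0(\vartheta)$ small enough for Proposition~\ref{three}, and the corresponding $\epsilon_0<1/2$. For $z\in\R$, let $\ell_0(z)$ be the infimum of those $\ell$ for which some $p$ of height $z$ has $\Theta(p,\epsilon_0\ell)\ge2-\epsilon_0$. By Lemma~\ref{close}, the points $p$ of height $z$ that qualify with $\ell\le1$ form a bounded set. Since $M$ is smooth and embedded, $\ell_0(z)>0$. Choose a qualifying $p(z)$, $\ell(z)$ with $\ell(z)\le2\ell_0(z)$. We regard $\ell(z)$ as the neck size at height $z$.

\begin{lemma}\label{scales}
For all $z,z'$ and $s\ge\ell(z)$,
\begin{gather}
c\,(\ell(z)/s)^{1+\epsilon}\le\alpha(p(z),s)^2\le C(\ell(z)/s)^{1-\epsilon},\label{decay}\\
\ell(z')\le C\ell(z)\big(1+|z-z'|/\ell(z)\big)^{2\epsilon}.\label{slow}
\end{gather}
\end{lemma}

\begin{proof}
Let $a_j=\alpha(p(z),\Lambda^j\ell(z))^2\le2\pi$. If $a_{j+1}>\Lambda a_j$ for some $j$, Proposition~\ref{three} forces the same for all larger $j$, which is absurd. So $\Lambda/2\le a_j/a_{j+1}\le2\Lambda$ for all $j\ge0$.

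For \eqref{decay} it remains to bound $a_0$ from below. Suppose $a_0\to0$ along a sequence of heights. Then $a_1\to0$, so by Lemma~\ref{planes}(a) a limit of $(M-p(z))/\ell(z)$ is a sum of planes in $B_4(0)$. It is $\delta$-close to $P$, so it has a point of density 2 at height $0$. This gives $\ell_0(z)\le\ell(z)/4$ far out in the sequence, a contradiction.

By Lemma~\ref{close}, $|p(z)-p(z')|\le R:=C(|z-z'|+\ell(z)+\ell(z'))$. Hence $\alpha(p(z'),R)\le2\alpha(p(z),2R)$. Now \eqref{decay} gives $\ell(z')\le C\ell(z)(R/\ell(z))^{2\epsilon}$, which implies \eqref{slow}.
\end{proof}

\begin{proposition}\label{asym}
After a horizontal translation, the following hold.
\begin{itemize}
\item[(a)] Outside a cylinder about the $z$-axis, $M$ consists of four graphs, and uniformly in $z$
$$|\nabla v_i|\le Cr^{-7/10},\qquad |v_1-v_3|+|v_2-v_4|+|v_1+v_2|\le Cr^{-1/3}.$$
\item[(b)] There is $r_1>0$ with $\Theta(p,r_1)\le2-\epsilon_0$ for all $p$, and $\sup_M|A|<\infty$.
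\end{itemize}
\end{proposition}

\begin{proof}
Let $(H_\gamma)$ be the statement that, for all $z$ and $s\ge\ell(z)$, on the $i$th wing at $(p(z),s)$,
$$|\nu\mp n_i|+s|A|\le C(\ell(z)/s)^{1-\gamma}.$$
By \eqref{curv}, \eqref{decay} and summation from infinity, $(H_{0.51})$ holds.

\emph{Step 1: consequences of $(H_\gamma)$, for $\gamma=0.51$ or $\gamma=0.3$.} Fix a base height. Translate and dilate so that it is $0$, with $p(0)=0$ and $\ell(0)=1$. Constants will not depend on the base height. For large $\rho$ put
$$L=\rho^{0.01},\qquad s=\rho^{\gamma+0.02}.$$
For $|z|\le\rho$ we have $\ell(z)\le CL$ by \eqref{slow}. Integrate $(H_\gamma)$ along the slice at height $z$. At distance $t\ge L$ from $p(z)$, each wing is then within $CLt^\gamma$ of its half-plane in $p(z)+P$. Comparing heights $z$ and $0$ at distance about $\rho$ gives $|p(z)'|\le CL\rho^\gamma\ll s$. So over $\{s\le r\le2\rho,\ |z|\le\rho\}$ the wings are graphs, with
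\begin{gather}
|v_i|\le s,\qquad |\nabla v_i|+r|D^2v_i|\le CLr^{\gamma-1},\qquad |\Delta v_i|\le CL^3r^{3\gamma-4},\label{graph}\\
|v_i(s,z)-p(z)\cdot n_i|\le CLs^\gamma.\label{inner}
\end{gather}
The bound on $\Delta v_i$ comes from the minimal surface equation. The rest of $M\cap\{r\le\rho,\ |z|\le\rho\}$ lies in $\{r\le2s\}$ and has area at most $Cs\rho$. We call it the \emph{core}. To have functions on whole half-planes, we set $v_i=0$ where $r<C_0+|z|^{\gamma+0.02}$, for a large constant $C_0$.

Call $\psi(r,z)$ a \emph{test function of scale $\rho$} if it is smooth on $\R^2$, is supported in the disc of radius $\rho$ about $0$, and satisfies $|D^m\psi|\le\rho^{-m}$ for $m\le6$. We claim that
\begin{equation}\label{sharp}
\Big|\int_{r>0}w\,\Delta\psi\Big|\le Cs^2/\rho
\end{equation}
if $\psi$ is even in $r$ and $w$ is $v_1-v_3$ or $v_2-v_4$, and also if $\psi$ is odd in $r$ and $w=\sum_iv_i$.

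To see this, use the vector field
$$Y=\psi a-(a\cdot X')\psi_ze_3\quad(\psi\text{ even, $a$ horizontal}),\qquad Y=\frac\psi r\,e_3\times X\quad(\psi\text{ odd}).$$
In both cases $|D^mY|\le C\rho^{-m}$ for $m\le3$. The symmetric part $\Sigma$ of $DY$ vanishes on the axis, so $|\Sigma|\le Cr/\rho^2$. Subtract $\int_P\dv_PY=0$ from $\int_M\dv_MY=0$. The core and $P\cap\{r\le s\}$ contribute $O(s^2/\rho)$.

Over the $i$th half-plane, write $Y=Y^\top+Y^nn_i$. The difference of the integrands, including the area element, is
$$v_i\,\partial_n\dv Y^\top+\nabla v_i\cdot(\nabla Y^n+\partial_nY^\top)+O\Big(\frac{r|\nabla v_i|^2+|v_i||\nabla v_i|}{\rho^2}+\frac{v_i^2}{\rho^3}\Big).$$
By \eqref{graph}, the error integrates to $O(s^2/\rho)$. After integration by parts, the main terms give $-\int v_i\Delta Y^n$. The boundary term on $r=s$ is $O(s^2/\rho)$, because $|\nabla Y^n+\partial_nY^\top|\le2|\Sigma|$. The region $r\le Cs$ contributes $O(s^2/\rho)$ to the integral in \eqref{sharp}. Finally, $Y^n=(a\cdot n_i)\psi$ in the even case and $Y^n=\psi$ in the odd case. This proves \eqref{sharp}.

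If $\psi$ is odd and $w$ is $v_1+v_3$ or $v_2+v_4$, apply Green's formula on $\{r>s\}$. Using \eqref{graph}, \eqref{inner} and $|\psi|\le r/\rho$, we get
\begin{equation}\label{rough}
\Big|\int_{r>0}w\,\Delta\psi\Big|\le C\big(Ls^\gamma+L^3s^{3\gamma-2}+s^2/\rho\big).
\end{equation}

Now let $w$ be one of these combinations, extended to $\R^2$ with the parity of its test functions. Suppose that $|\int w\Delta\psi|\le C\rho^b$ at all large scales, where $-1/3\le b<1$. We claim that
\begin{equation}\label{grad}
|\nabla w(r,z)|\le Cr^{b-1}\qquad\text{for large $r$ and }|z|\le30r .
\end{equation}
Let $\Gamma$ be the fundamental solution with pole $(r,z)$. Let $\chi_k$ be a standard cut-off function for the disc of radius $2^{k-2}r$ about the pole, and put $I_k=\int w\,\Delta((1-\chi_k)\nabla\Gamma)$. By Green's formula and \eqref{graph}, $I_0=\pm\nabla w(r,z)+O(r^{3\gamma-2.97})$. By hypothesis, $|I_{k+1}-I_k|\le C(2^kr)^{b-1}$. Since $w$ grows sublinearly, $I_k\to0$. Summation gives \eqref{grad}.

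\emph{Step 2: improvement.} For $\gamma=0.51$, the right sides of \eqref{sharp} and \eqref{rough} are at most $C\rho^{0.3}$. So \eqref{grad} gives $|\nabla v_i|\le Cr^{-0.7}$ for each $i$. The base height was arbitrary, so with interior estimates this proves $(H_{0.3})$.

From now on $\gamma=0.3$, so that $s^2/\rho\le\rho^{-1/3}$. By \eqref{sharp} and \eqref{grad}, for $w=v_1-v_3$, $v_2-v_4$ and $\sum_iv_i$ there are constants $w_\infty$ with
\begin{equation}\label{limit}
|w_\infty|\le C,\qquad|w(r,0)-w_\infty|\le Cr^{-1/3}.
\end{equation}

\emph{Step 3: the necks have comparable size.} Let $m$ be the image of the measure $\nu_3^2\,d{\mathcal H}^2$ on $M$ under the height function. It is locally finite by $(H_{0.3})$. Use \eqref{tension} with a cut-off $\chi$ of scale $\rho$, and with $F$ supported in $[-\rho,\rho]$ and $|F^{(k)}|\le\rho^{1-k}$ for $k\le2$.

On $M\cap\{r\le\rho,\ |z|\le\rho\}$ we have $|X'\cdot\nu|\le Cs$, and the integral of $|\nu_3|$ over this set is at most $Cs\rho$. The integral of $\nu_3^2$ over $M\cap\{r\ge\rho/2,\ |z|\le\rho\}$ is at most $Cs^2$. Hence
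$$\Big|\int F'\,dm\Big|\le Cs^2\le C\rho^{2/3}.$$
Fix $\phi\in C_c^\infty(\R)$ that is nonnegative, is positive on $[-1,1]$, and has integral 1. Put
$$\tau(z,\rho)=\rho^{-1}\int\phi((t-z)/\rho)\,dm(t).$$
The last estimate gives $|\tau(0,\rho)-\tau(z,\rho')|\le C\rho^{-1/3}$ for $|z|\le\rho\le\rho'\le2\rho$. So $\tau=\lim_{\rho\to\infty}\tau(z,\rho)$ exists and is independent of $z$, and $|\tau-\tau(0,\rho)|\le C\rho^{-1/3}$.

By \eqref{decay}, $\tau(0,\rho)\ge c\rho\,\alpha(0,\rho)^2\ge c\rho^{-\epsilon}$. Taking $\rho$ to be a large constant gives $c\le\tau\le C$. The number $\tau$ scales like a length and does not depend on the base height. Undoing the normalization, we obtain $c\tau\le\ell(z)\le C\tau$ for all $z$.

\emph{Step 4: conclusion.} We compare \eqref{limit} for the base heights $0$ and $z$, in a fixed unit of length. At height $z$, the graph functions based at $p=p(z)$ are $v_i(r+p\cdot d_i,z)-p\cdot n_i$. They differ from $v_i(r,0)-p\cdot n_i$ by $o(1)$ as $r\to\infty$. So the two limits of $v_1-v_3$ differ by $2p\cdot n_1$, those of $v_2-v_4$ differ by $2p\cdot n_2$, and those of $\sum v_i$ agree. As the limits are uniformly bounded, $p(z)'$ is bounded.

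Therefore the $v_i$ are defined for all $z$ and all $r\ge R_0$, with $|\nabla v_i|\le Cr^{-0.7}$, and \eqref{limit} holds uniformly in $z$. A horizontal translation makes $w_\infty=0$ for $v_1-v_3$ and $v_2-v_4$. For $w=\sum v_i$, apply \eqref{sharp} to the dilates of a fixed odd $\psi$ and let $\rho\to\infty$. This gives $w_\infty\int\partial_r\psi(0,z)\,dz=0$, so $w_\infty=0$. This proves (a).

The first part of (b) holds because $\inf\ell_0>0$. If $|A|$ were unbounded, the usual rescaling at points of nearly maximal curvature would give a smooth nonflat limit of $M$ with density ratios at most $2-\epsilon_0$. By Lemma~\ref{planes}(b), its tangent cone at infinity would be a plane of multiplicity one. This contradicts the monotonicity formula.
\end{proof}

\section{Symmetry and conformal structure}\label{s:sym}

By Proposition~\ref{asym}(b), every sequence of vertical translates of $M$ has a subsequence converging smoothly, with multiplicity one, to a properly embedded surface $M'$. This surface satisfies Proposition~\ref{asym}(a). It is connected, since otherwise it would have two components of density 1 at infinity, and these would be disjoint planes.

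Let $\Omega$ be the component of $\R^3\setminus M$ that contains both ends of the $x_2$-axis. Let $\nu=(\nu_1,\nu_2,\nu_3)$ point out of $\Omega$.

\begin{lemma}\label{mirror}
$M$ is symmetric in the planes $x_1=0$ and $x_2=0$, and meets them orthogonally. Moreover $\nu_1>0$ where $x_1>0$, and $\nu_2<0$ where $x_2>0$.
\end{lemma}

\begin{proof}
Call $t$ \emph{good} if reflection in $\{x_1=t\}$ maps $\overline\Omega\cap\{x_1>t\}$ into $\overline\Omega$. This is a closed condition. By Proposition~\ref{asym}(a), a line parallel to the $x_1$-axis with $|x_2|$ large meets $\overline\Omega$ in a segment. The $x_1$-coordinate of its midpoint tends to $0$ as $|x_2|\to\infty$, uniformly in $z$. Also $x_1$ is bounded on $\overline\Omega\cap\{|x_2|\le R\}$ for each $R$. So all large $t$ are good.

Let $t_0\ge0$ be minimal such that every $t\ge t_0$ is good, and suppose $t_0>0$. There are $t_k\uparrow t_0$ and points $X_k\in\overline\Omega\cap\{x_1>t_k\}$ whose reflections $X_k^*$ in $\{x_1=t_k\}$ are not in $\overline\Omega$. By the statement about midpoints, $X_k'$ is bounded. Translate $X_k$ to height $0$ and pass to limits $M'$, $\Omega'$, $X$ and $X^*$. Then $t_0$ is good for $\Omega'$, $X\in\overline{\Omega'}$, and $X^*\notin\Omega'$.

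If $X\ne X^*$, both points lie on $M'$, and $M'$ and its reflection touch from one side at $X^*$. If $X=X^*$, then $X\in M'$. The segment from $X_k^*$ to $X_k$ contains a point of the surface with $\nu_1\le0$, while $\nu_1(X)\ge0$ because $t_0$ is good. So $\nu_1(X)=0$, and the two surfaces are tangent at $X$ and ordered on the side $x_1<t_0$.

In either case, the maximum principle or Hopf's lemma, together with analyticity, shows that $M'$ is symmetric in $\{x_1=t_0\}$. This contradicts the statement about midpoints, which holds for $M'$ too. Thus all $t\ge0$ are good, and the same argument from the other side gives the symmetry in $x_1=0$.

A symmetric embedded surface tangent to its mirror would lie in it, so the intersection is orthogonal. Goodness gives $\nu_1\ge0$ for $x_1>0$. The inequality is strict, since $\nu_1$ is a Jacobi field that does not vanish identically. For $x_2$, use the other component of $\R^3\setminus M$.
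\end{proof}

Let $\HH$ be the upper half-plane and $Q=M\cap\{x_1\ge0,\ x_2\ge0\}$.

\begin{lemma}\label{conformal}
The heights at which $M$ meets the $z$-axis form a sequence $t=(t_j)_{j\in{\mathbf Z}}$ with
\begin{equation}\label{spacing}
0<c\le t_{j+1}-t_j\le C .
\end{equation}
There is a homeomorphism $\zeta:Q\to\overline\HH$, conformal in the interior, with $\re\zeta=z$. The functions $x_1,x_2$ are positive and harmonic on $\HH$ and bounded on $\R$. With a suitable numbering, $x_1$ vanishes on $E=\bigcup[t_{2j},t_{2j+1}]$ and $x_2$ vanishes on $\tilde E=\bigcup[t_{2j-1},t_{2j}]$. Each has zero normal derivative on the rest of $\R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{mirror}, $\nu$ is vertical exactly on the axis. So Proposition~\ref{asym}(b) gives the lower bound in \eqref{spacing}.

At a fixed height, follow the boundary of the quadrant from the end of the $x_1$-axis to the end of the $x_2$-axis. This path starts outside $\Omega$ and ends inside. By the signs of $\nu_1$ and $\nu_2$, it enters $\Omega$ each time it meets $M$. So $\partial Q$ has exactly one point at each height. This point stays within bounded distance of the axis, and it passes from one mirror to the other at each $t_j$.

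Between consecutive $t_j$, therefore, $M$ misses one of the mirrors. If there were arbitrarily long intervals free of the $t_j$, some limit $M'$ would miss a mirror, because it can only meet it transversally. Then $M'$ would be disconnected. This gives the upper bound.

Along a horizontal slice of $Q$, the functions $x_1$ and $x_2$ increase together, and the slice has only one end at infinity. So each slice is a single arc from $\partial Q$ to infinity, and $Q$ is a topological half-plane. The harmonic conjugate $z^*$ of $z$ is constant on $\partial Q$, since the conormal there is horizontal. Normalize it to vanish there. With the right orientation, it increases from $0$ to $\infty$ along each slice. Take $\zeta=z+iz^*$. The Neumann conditions express the orthogonality in Lemma~\ref{mirror}.
\end{proof}

\section{A convexity theorem}\label{s:convex}

This section is independent of the preceding ones. We write $\zeta=x+iy$, and $E$, $u$ are as in Theorem~\ref{convex}. We call the intervals $(t_{2j-1},t_{2j})$ \emph{gaps}. The function $u$ is even in $y$, and on $\HH$ it is given by the classical formula
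$$k:=u_y+iu_x=\prod_{j=1}^n\frac{\zeta-c_j}{\sqrt{(\zeta-t_{2j-1})(\zeta-t_{2j})}}=1+O(|\zeta|^{-2}).$$
The points $c_j$, one in each gap, are determined by the vanishing of the integral of $k$ over each gap. They depend smoothly on $t$. The formula shows that $|\arg k|<\pi/2$, that is, $u_y>0$ in $\HH$.

Near $t_j$, $u$ is the real part of an odd power series in $\sqrt{(-1)^j(t_j-\zeta)}$ with real coefficients, the first of which is $a_j>0$. So $k^2$ has a simple pole at $t_j$, with residue
$$\Phi_j=(-1)^ja_j^2/4 .$$
The function $\psi_j=(-1)^j\partial u/\partial t_j$ is nonnegative. It has the singularity $\frac12a_j\re\,((-1)^j(t_j-\zeta))^{-1/2}$ at $t_j$, and it is the Poisson integral of its boundary values. Green's formula for $u$ and $\psi_j$ in $\HH$ has contributions only from $t_j$ and from $\infty$. It gives
\begin{equation}\label{mass}
\int_\R\psi_j(x,y)\,dx=\pi a_j^2/4\qquad\text{for all }y .
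\end{equation}
Thus $\pi\Phi$ is the gradient of $\int_\R u\,dx$. The matrix $H_{ij}=\partial\Phi_j/\partial t_i$ is symmetric, and we must show that $H\ge0$.

We use the harmonic functions generated by translation and by a weighted dilation:
$$p=u_x,\qquad q=xu_x+yu_y-\tfrac12u .$$
They are linearly independent, vanish on $E\setminus\{t_j\}$, and have zero normal derivative on the gaps. Moreover
\begin{equation}\label{ends}
\begin{gathered}
q-t_jp=O(|\zeta-t_j|^{3/2}),\quad q/p=t_j+O(|\zeta-t_j|^2)\qquad\text{at }t_j,\\
p=O(y|\zeta|^{-3}),\quad q=\tfrac12y+O(y|\zeta|^{-2})\qquad\text{at }\infty,
\end{gathered}
\end{equation}
with the corresponding bounds on derivatives.

\begin{lemma}\label{stream}
The function $\eta=\frac12(uu_y-y|\nabla u|^2)$ satisfies $p\nabla q-q\nabla p=(-\eta_y,\eta_x)$. It is positive in $\HH$ and tends to zero at $\R\cup\{\infty\}$.
\end{lemma}

\begin{proof}
The identity follows by differentiation from $\Delta u=0$. The boundary values follow from the expansions of $u$; at $t_j$ the leading terms cancel.

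Since $u_y>0$, the function $u$ and its conjugate are local conformal coordinates. In these coordinates $l:=2\eta/|\nabla u|^2=u\,\partial y/\partial u-y$. As $y$ is harmonic, this gives $\Delta l=2u^{-1}\nabla u\cdot\nabla l$. We have $l\ge-y$ in $\HH$, and $l\to0$ at infinity. By the maximum principle, $l>0$ or $l\equiv0$. The second alternative would make $q/p$ constant.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{convex}]
We construct a space of test functions of dimension at least $2n$, each of which is piecewise a linear combination of $p$ and $q$.

\emph{Step 1: a decomposition of $\HH$.} Call a common zero of $p$ and $q$ in $\HH$ a \emph{vortex}. Elsewhere write $(p,q)=\varrho(\cos\varphi,\sin\varphi)$, with $\varrho>0$ and $\varphi\in\R/2\pi{\mathbf Z}$. By Lemma~\ref{stream},
\begin{equation}\label{conj}
\varrho^2\nabla\varphi=(-\eta_y,\eta_x).
\end{equation}
So $\eta$ is strictly monotone along regular level arcs of $\varphi$.

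In the coordinates $\sqrt{\zeta-t_j}$ and $1/\zeta$, the functions $p,q$ are real parts of meromorphic functions. Hence they are globally subanalytic on $\HH$, and the finiteness and triviality theorems for such functions apply \cite{DM}.

There are finitely many vortices. Indeed, $\eta$ is a positive constant on each component of the set of vortices, so such a component is compact. A compact analytic set of dimension one contains a loop, and $p$ cannot vanish on a loop.

Choose a finite set $Z$ of angles that contains the critical values of $\varphi$, and whose complementary arcs $I$ have length less than $\pi$. We may assume that $\varphi$ is a trivial fibration over each $I$. For an angle outside $Z$, the components of the level set are open arcs, which we call \emph{leaves}. Orient them by increasing $\eta$. By Lemma~\ref{stream}, a leaf ends at a vortex, and it starts at a different vortex or on $\R\cup\{\infty\}$.

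A \emph{face} $f$ is a component of $\varphi^{-1}(I)$ for some $I=I_f$. It contains exactly one leaf of each level in $I_f$. After enlarging $Z$, we may assume that all leaves of $f$ end at the same vortex, its \emph{top}. We may also assume that they either all start at the same vortex, its \emph{bottom}, or all start on the boundary. Then $(\varphi,\eta)$ maps $f$ diffeomorphically onto a rectangle $I_f\times(\eta_f^-,\eta_f^+)$.

The faces are the complementary regions of a finite graph. Its nodes are the vortices, the critical points of $\varphi$, and the boundary $\R\cup\{\infty\}$ collapsed to a point. Its edges are the regular level arcs with level in $Z$. Let $N_f,N_e,N_v,N_c$ be the numbers of faces, edges, vortices and critical points. Euler's formula on the sphere gives
\begin{equation}\label{euler}
N_f\ge N_e-N_v-N_c+1 .
\end{equation}

Go once clockwise around a vortex $v$, through the sectors between consecutive edges. By \eqref{conj}, across a sector in which leaves end, $\varphi$ increases through an arc $I_f$. Across a sector in which leaves start, it decreases through an arc $I_f$. The remaining sectors have the same level on both sides. No face contains both leaves ending at $v$ and leaves starting at $v$.

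We thus obtain a closed walk on the cyclically ordered set $Z$. It has one upward step for each face with top $v$, and one downward step for each face with bottom $v$. The walk is not empty, since every combination of $p$ and $q$ has nodal arcs at $v$. Let $T_v$ be its number of upward steps and $k_v$ its winding number. Then
\begin{equation}\label{count}
\sum_vT_v=N_f,\qquad\sum_vk_v\ge n .
\end{equation}
The first statement is clear. For the second, $k_v$ is the number of leaves of any given level that end at $v$, minus the number that start there. So $\sum k_v$ is the number of leaves of that level that start on the boundary. For small $\sigma$, the function $p+\sigma q$ has the sign $(-1)^{j+1}$ near $t_j$. Hence its nodal set reaches each of the $2n$ arcs into which the $t_j$ divide $\R\cup\{\infty\}$. For generic $\sigma$, this nodal set consists of the vortices and the leaves of two opposite levels. So $2\sum k_v\ge2n$.

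\emph{Step 2: the test functions.} Consider the continuous functions $V$ on $\HH$ that have the form
$$V=\alpha_fp+\beta_fq=\varrho\,h_f(\varphi),\qquad h_f=\alpha_f\cos\varphi+\beta_f\sin\varphi,$$
on each face $f$, with constants $\alpha_f,\beta_f$. Continuity is one linear condition for each edge.

At a critical point all edges have the same level. So the condition on any one of them follows from the conditions on the others. At each critical point, drop the condition on one edge along which $\eta$ increases away from that point. The dropped conditions are recovered one by one, in order of increasing $\eta$. By \eqref{euler}, our functions therefore form a space of dimension at least
$$2N_f-N_e+N_c\ge N_f-N_v+1 .$$

Put $B_f=\int_{I_f}(h_f'^2-h_f^2)\,d\varphi$ and
$$K_v=\sum_{f\text{ with top }v}B_f-\sum_{f\text{ with bottom }v}B_f .$$
We claim that $T_v-2k_v-1$ linear conditions suffice to ensure $K_v\le0$. The functions $h_f$ join continuously along the walk of $v$. Each $h_f$ is determined by its two end values, and it minimizes $\int(h'^2-h^2)$ among functions with these end values, because $|I_f|<\pi$.

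If two consecutive steps have opposite directions, impose that the values before and after them agree. Their contributions then cancel, and we delete both steps. This uses one condition and lowers $T_v$ by one. If they are the only two steps, no condition is needed; this settles the case $k_v=0$. Otherwise we arrive at a monotone walk, that is, a subdivided circle of length $2\pi|k_v|$.

If $k_v<0$, impose that the Fourier coefficients of $h$ on this circle of order less than $|k_v|$ vanish. These are $2|k_v|-1$ conditions, and they give $\int(h'^2-h^2)\ge0$.

If $k_v>0$, require the values at the nodes to be those of a trigonometric polynomial of degree at most $k_v$ in $\varphi/k_v$. There are at least $3k_v$ nodes, so these values form a space of dimension $2k_v+1$. Such a polynomial has $\int(h'^2-h^2)\le0$, and by the minimizing property so does $h$. This proves the claim.

Impose these conditions at all vortices. By \eqref{count}, the remaining dimension is at least $1+2\sum k_v\ge2n+1$. By \eqref{ends}, edges that reach $\infty$ lie in $\{p=0\}$, so all faces adjacent to $\infty$ have the same $\beta_f$. Impose finally that it vanishes. We obtain a space $\mathcal V$ with $\dim\mathcal V\ge2n$, on which
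\begin{equation}\label{K}
K:=\sum_f(\eta_f^+-\eta_f^-)B_f=\sum_v\eta(v)K_v\le0 .
\end{equation}

\emph{Step 3: the energy identity.} Let $V\in\mathcal V$. By \eqref{ends}, edges that reach $t_j$ lie in $\{q=t_jp\}$. So $\xi_j=\alpha_f+\beta_ft_j$ is the same for all faces adjacent to $t_j$, and $V=\xi_jp+O(|\zeta-t_j|^{3/2})$. Let a dot denote the derivative with respect to $t$ in the direction $\xi$. Then $U=-\dot u$ is harmonic, satisfies the same boundary conditions as $p$, is $O(|\zeta|^{-1})$ at infinity, and
$$U=\xi_jp-(\dot a_j/a_j)\,u+O(|\zeta-t_j|^{3/2})\qquad\text{at }t_j .$$

Since $p,q$ are harmonic, $\Delta\varrho=\varrho|\nabla\varphi|^2$. With $h=V/\varrho$ we therefore have
$$|\nabla V|^2=\dv(h^2\varrho\nabla\varrho)+(h_f'^2-h_f^2)\,\varrho^2|\nabla\varphi|^2 .$$
By \eqref{conj}, $\varrho^2|\nabla\varphi|^2$ is the absolute value of the Jacobian of $(\varphi,\eta)$. So the last term integrates to $K$. The field $h^2\varrho\nabla\varrho$ is continuous across edges. It has no flux through the vortices, through $\R\setminus\{t_j\}$, or at infinity. By \eqref{ends}, its flux through a small half-circle $\gamma_j$ about $t_j$ differs by $o(1)$ from that of $V\nabla V$.

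Put $R=V-U$. Integrate $|\nabla R|^2=|\nabla V|^2+\dv((U-2V)\nabla U)$ over the part of $\HH$ outside the $\gamma_j$. If $\partial$ denotes the radial derivative from $t_j$, we get
$$\int_\HH|\nabla R|^2=K-\sum_j\lim\int_{\gamma_j}(U\partial R-R\,\partial U+R\,\partial R).$$
Here $R=(\dot a_j/a_j)u+O(|\zeta-t_j|^{3/2})$, and $\int_{\gamma_j}(p\,\partial u-u\,\partial p)\to-(-1)^j\pi a_j^2/4$. Hence
\begin{equation}\label{energy}
\int_\HH|\nabla R|^2=K+\frac\pi2\sum_j\xi_j\dot\Phi_j=K+\frac\pi2\langle H\xi,\xi\rangle .
\end{equation}
If $\xi=0$, then $R=V$, and \eqref{K} and \eqref{energy} give $V=0$. So the linear map $V\mapsto\xi$ from $\mathcal V$ to $\R^{2n}$ is injective, and hence onto. Now \eqref{K} and \eqref{energy} show that $\langle H\xi,\xi\rangle\ge0$ for every $\xi$.
\end{proof}

We also need bounds that do not depend on $n$.

\begin{lemma}\label{hess}
If consecutive $t_j$ satisfy \eqref{spacing}, then $0\le u-|y|\le C$ and $|H_{ij}|\le C(1+|i-j|)^{-2}$, with $C$ independent of $n$.
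\end{lemma}

\begin{proof}
The maximum $m$ of $u-|y|$ is attained in a gap. A disc of fixed radius about that point contains an interval of $E$ of fixed length. So $m\le(1-c_0)(m+C)$ for some $c_0>0$, which bounds $m$. Comparison in a slit disc then gives $a_j\le C$.

Let $i\ne j$ and $d=|t_i-t_j|/2$. The function $\psi_i$ is subharmonic off $t_i$. So \eqref{mass} and the mean value inequality give $\psi_i\le C/d$ on the circle $|\zeta-t_j|=d$. The function
$$b=3u/d+d^{-2}\re\,(\zeta-t_j)^2$$
is harmonic off $E$ and nonnegative on $E$. It is at least 1 on that circle, because $u\ge|y|$. Hence $\psi_i\le Cb/d$ inside the circle. Letting $\zeta\to t_j$ within the gap gives $|\partial a_j/\partial t_i|\le Ca_j/d^2$. This bounds $H_{ij}$ for $i\ne j$. The bound on $H_{jj}$ follows because $\sum_iH_{ij}=0$, by translation invariance.
\end{proof}

\section{Main uniqueness theorems}\label{s:main}

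Let $t=(t_j)_{j\in{\mathbf Z}}$ be any sequence satisfying \eqref{spacing}. Keep only the gaps $(t_{2j-1},t_{2j})$ with $|j|\le N$, and denote the objects of Section~\ref{s:convex} by $u^N$, $\Phi^N$ and $H^N$. We extend $H^N$ by zero to all indices.

By Lemma~\ref{hess}, $u^N$ increases to a function $u$ that vanishes on $E=\bigcup[t_{2j},t_{2j+1}]$, is harmonic elsewhere, and has $u-|y|$ bounded. The first argument in the proof of that lemma, applied to a difference, shows that these properties determine $u$.

Let $k=u_y+iu_x$ on $\HH$. Then $\re k>0$ and $k(iy)\to1$ as $y\to\infty$. By reflection, $k^2$ is meromorphic on $\C$, and it is bounded outside fixed small discs about the $t_j$. Its poles $t_j$ are simple, with residues $\Phi_j(t)=\lim_N\Phi_j^N(t)$ of sign $(-1)^j$. A tilde will denote the same objects for $\tilde E=\bigcup[t_{2j-1},t_{2j}]$.

\begin{proof}[\bf Proof of Theorem~\ref{main}]
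Let $t$ be the sequence of Lemma~\ref{conformal}. By that lemma and the Herglotz representation of positive harmonic functions,
$$x_1=a\,u,\qquad x_2=b\,\tilde u$$
for constants $a,b$. These are positive, since $x_1,x_2$ are unbounded on $Q$. Conformality says that $a^2k^2+b^2\tilde k^2=1$. Hence
\begin{equation}\label{critical}
a^2+b^2=1,\qquad a^2\Phi_j(t)+b^2\tilde\Phi_j(t)=0\quad\text{for all }j .
\end{equation}

Put $\xi_j=t_{j+2}-t_j$ and $t(s)=t+s\xi$ for $0\le s\le1$. The sequence $\xi$ is bounded, and every $t(s)$ satisfies \eqref{spacing}. The sequence $t(1)$ is a renumbering of $t$, so it also satisfies \eqref{critical}. We shall show that $\xi$ is constant.

\emph{Step 1: the residues do not depend on $s$.} Let
$$W^N=\int_0^1\big(a^2H^N+b^2\tilde H^N\big)(t(s))\,ds .$$
By \eqref{critical} at $s=0$ and $s=1$, we have $(W^N\xi)_j\to0$ as $N\to\infty$, for each $j$.

For large $m$, let $\chi_j=1$ for $|j|\le m$ and $\chi_j=(2-\log|j|/\log m)_+$ otherwise. This logarithmic cut-off satisfies $\sum_{i\ne j}(\chi_i-\chi_j)^2(i-j)^{-2}\le C/\log m$. By symmetry of $W^N$,
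$$\langle W^N\chi\xi,\chi\xi\rangle=\sum_j\chi_j^2\xi_j(W^N\xi)_j-\frac12\sum_{i,j}W^N_{ij}\xi_i\xi_j(\chi_i-\chi_j)^2 .$$
So Lemma~\ref{hess} gives $\limsup_N\langle W^N\chi\xi,\chi\xi\rangle\le C/\log m$.

By Theorem~\ref{convex}, $H^N$ and $\tilde H^N$ are positive semidefinite. For fixed $j$, the Cauchy--Schwarz inequality and Lemma~\ref{hess} therefore give
$$|(H^N\xi)_j|\le C\langle H^N\chi\xi,\chi\xi\rangle^{1/2}+C/m .$$
Integrate in $s$, and let $N\to\infty$ and then $m\to\infty$. We find that $\Phi_j(t(s))=\Phi_j(t)$ for all $s$. The same holds for $\tilde\Phi_j$.

\emph{Step 2: periodicity.} Fix $s$, and form $k$ and $\tilde k$ for $t(s)$. By Step 1 and \eqref{critical}, $a^2k^2+b^2\tilde k^2$ is entire and bounded, so it equals 1. Thus $g=ak+ib\tilde k$ has reciprocal $ak-ib\tilde k$.

In $\HH$ we have $\re(g+1/g)>0$ and $\im(g-1/g)>0$, so $g$ takes values in the open first quadrant. It is real on the interior of $E$ and imaginary on the interior of $\tilde E$. Hence $G=g^2$ is a real meromorphic function that maps $\HH$ into $\HH$. It is bounded along the imaginary axis near infinity, and
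$$G+G^{-1}+2=4a^2k^2 .$$
Such a function has negative residues at its poles and positive derivative at its zeros. So its poles are the $t_i(s)$ with $i$ odd, with residues $4a^2\Phi_i$. Its zeros are the $t_j(s)$ with $j$ even, where $G'=(4a^2\Phi_j)^{-1}$. Differentiating the Herglotz representation of $G$, we obtain
$$\frac1{16a^4\Phi_j}=\sum_{i\text{ odd}}\frac{|\Phi_i|}{\big(t_i-t_j+s(\xi_i-\xi_j)\big)^2}\qquad\text{for even }j .$$
The left side does not depend on $s$. Each term on the right is convex in $s$, and strictly so unless $\xi_i=\xi_j$. Hence $\xi$ is constant.

\emph{Step 3: identification.} After a dilation and a vertical translation, we have $t_{j+2}=t_j+2\pi$ and $(t_{-1},t_0)=(-2\phi,2\phi)$ for some $\phi\in(0,\pi/2)$. The surface $S_\phi$ has the properties listed in Lemmas~\ref{mirror} and \ref{conformal}. Its equation shows that it has this same sequence $t$ and the same set $E$. The sequence determines $u$ and $\tilde u$, and by \eqref{critical} it determines $a$ and $b$. So $M$ and $S_\phi$ have the same quarter
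$$\{(a\,u(\zeta),\ b\,\tilde u(\zeta),\ \re\zeta):\ \zeta\in\overline\HH\}.$$
By symmetry, $M=S_\phi$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{growth}]
Suppose $M$ is not a plane. By the monotonicity formula and Lemma~\ref{planes}(b), every tangent cone at infinity is a sum of two planes. If these planes are distinct for one such cone, Theorem~\ref{main} applies.
\end{proof}

\end{document}
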